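\documentclass[letterpaper]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\HH}{\mathbb H}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\title{Kleinian limit sets that are locally Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated Kleinian group whose limit set is connected and is not the whole sphere. We prove that if an open subset of the limit set is quasiconformally equivalent to an open subset of the Julia set of a rational map, then $\Gamma$ is geometrically finite and its limit set contains no Sierpi\'nski carpet. The rational map is arbitrary. In particular, the conjecture of Lodge, Lyubich, Merenkov and Mukherjee on the inequivalence of Julia sets and limit sets holds, even locally, for all finitely generated geometrically infinite groups. It follows that the circle and the fat Basilica are, up to quasiconformal maps, the only connected sets that are both polynomial Julia sets and limit sets of finitely generated Kleinian groups.
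\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Limit sets versus Julia sets}

We show that local quasiconformal geometry separates two large classes of limit sets from all Julia sets: those of geometrically infinite groups, and those that contain a Sierpi\'nski carpet. We use the following weak notion of equivalence.

\begin{definition}
Compact sets $S,S'\subset\Ch$ are \textit{locally equivalent} if there are an open set $U$ meeting $S$ and a quasiconformal embedding $\phi\colon U\to\Ch$ with $\phi(U\cap S)=\phi(U)\cap S'$.
\end{definition}

Lodge, Lyubich, Merenkov and Mukherjee \cite{LLMM} conjectured that a connected Julia set, other than a Jordan curve or the sphere, is never a quasiconformal image of a Kleinian limit set. Luo and Ntalampekos \cite[Theorem 1.5]{LN24} found a gasket Julia set and a gasket limit set that are locally equivalent, and they expected that carpets behave differently. Luo, Mj and Mukherjee \cite{LMM26} then disproved the conjecture: the fat Basilica $\J(z^2-3/4)$ is a quasiconformal image of a limit set. The question is thus where the two classes of sets can meet. In both examples the group is geometrically finite and the set contains no carpet. Our main result is that both features are forced.

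\begin{theorem}[Local inequivalence]\label{thm:main}
Let $\Gamma$ be a finitely generated Kleinian group whose limit set $\Lambda\neq\Ch$ is connected. Suppose that $\Lambda$ is locally equivalent to the Julia set of a rational map of degree at least $2$. Then
\begin{enumerate}[label=\normalfont(\arabic*)]
\item $\Gamma$ is geometrically finite, and
\item no subset of $\Lambda$ is homeomorphic to the Sierpi\'nski carpet.
\end{enumerate}
\end{theorem}

Earlier positive results concern special topological types. Global inequivalence of carpets was proved by Merenkov \cite{Mer14} for convex cocompact groups, by Bonk--Lyubich--Merenkov \cite{BLM16} for postcritically finite maps, and by Qiu--Yang--Zeng \cite{QYZ19} for semi-hyperbolic maps. Luo--Zhang \cite{LZ24} treated the Apollonian gasket, and geometrically finite gaskets when the map is quadratic. The closest local result is due to Merenkov \cite{Mer26}. It assumes that both sets are carpets, the group is convex cocompact and the map is postcritically finite.

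Part (1) is the main content of Theorem \ref{thm:main}. For hyperbolic rational maps it is easy, since their Julia sets are porous and degenerate limit sets are not. Recurrent critical points remove this distinction. For example, the Feigenbaum Julia set and the limit set of a singly degenerate surface group are both dendrites that fill the plane under suitable magnifications, and this resemblance is a central theme of \cite{McM96}.

The conditions in the theorem are necessary conditions only. We do not classify the geometrically finite carpet-free limit sets that are equivalent to Julia sets. In particular, geometrically finite gaskets are not treated here.

\subsection{Applications}

\begin{corollary}[Julia sets that are not Kleinian]\label{cor:julia}
Let $\J\neq\Ch$ be a Julia set that has Hausdorff dimension $2$, or is a dendrite, or contains a Sierpi\'nski carpet. Then $\J$ is not locally equivalent to any connected limit set of a finitely generated Kleinian group.
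\end{corollary}

In combination with \cite{LMM26} we obtain a complete answer for polynomials.

\begin{corollary}[Polynomials]\label{cor:poly}
A connected polynomial Julia set is a quasiconformal image of the limit set of a finitely generated Kleinian group if and only if it is a quasiconformal image of the circle or of $\J(z^2-3/4)$.
\end{corollary}

\begin{corollary}[Conformal dimension]\label{cor:dim}
If the group $\Gamma$ in Theorem \ref{thm:main} has no parabolic elements, then it is convex cocompact and $\Lambda$ has conformal dimension $1$.
\end{corollary}

\subsection{Proof outline}

Linearizing the rational map $f$ at a repelling cycle turns a local equivalence into a quasiregular map from $\Lambda$ minus a point onto the Julia set (Section \ref{sec:sym}). The degenerate ends of $\Gamma$ determine continua in $\Lambda$, which we call pieces, and we follow their images under $f$. There are four steps.

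First, $\Lambda$ contains no canonical Schottky set that stays connected when countably many points are removed (Section \ref{sec:rigid}). This excludes compressible degenerate ends. Second, the tree dual to an ending lamination yields arcs along which $\Lambda$ is asymptotically dense. Such arcs contain no periodic points, and a fixed point argument on trees then shows that all pieces wander (Section \ref{sec:hairy}).

Third, a wandering piece touches neither another piece nor a component of $\Ch\setminus\Lambda$ (Section \ref{sec:isolated}), and it cannot be reached by a chain of such components (Section \ref{sec:clusters}). For the last assertion we measure a path by how often it crosses $\Lambda$, and show that $f$ would shorten a shortest periodic path. Fourth, a hierarchy of the $3$-manifold places every such piece, and every carpet, in a Schottky set of the kind excluded in the first step (Section \ref{sec:proof}).

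Several ideas are borrowed. Rescaling local maps to global symmetries, and extending a local equivalence by a functional equation, come from \cite{BKM09,Mer14,Mer26}. Hairiness is a variant of a notion in \cite{McM96}. The relation between multiple points of Cannon--Thurston maps and non-conical points is studied in \cite{JKLO}, and fixed point arguments on dendrites in \cite{BFMOT}. Our clusters are modelled on those of \cite{DHS}. Hierarchies are used to locate carpets in \cite{CM22,HLu26}.

\section{Preliminaries on Kleinian groups}\label{sec:prelim}

In this section $G$ is a finitely generated, torsion-free, non-elementary Kleinian group with limit set $\Lambda(G)$ and non-empty domain of discontinuity $\Omega(G)$. We fix a point $o$ in the convex hull $C(G)$ of $\Lambda(G)$. A family of sets is \textit{null} if for each $\varepsilon>0$ only finitely many members have spherical diameter greater than $\varepsilon$. For background see \cite{Mar16}.

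\subsection{Faces, regions and pieces}

Let $(N,P)$ be a relative compact core of $M=\HH^3/G$, where $P\subset\partial N$ consists of the annuli and tori facing the cusps. By tameness \cite{Ago04,CG06}, each component of $\partial N\setminus P$ faces a product end, which is geometrically finite or degenerate. Let $\Delta$ be the union of the degenerate components and the annuli of $P$ adjacent to them. The components of $\Delta$ are the \textit{degenerate faces}. Thus $G$ is geometrically finite if and only if $\Delta=\emptyset$.

Consider the closed part of $M$ that lies behind $\Delta\cup P$. The components of its preimage in $\HH^3$ are called \textit{regions}. A region is either \textit{degenerate}, meaning that it lies behind a degenerate face, or a horoball at a bounded parabolic point. The group acts cocompactly on the part of $C(G)$ outside the regions.

A point $z\in\Lambda(G)$ is \textit{conical} if the ray $[o,z)$ returns to some compact subset of $M$ at arbitrarily large times. Otherwise the ray eventually stays in one region, called the \textit{class} of $z$. The stabilizer $H$ of a degenerate region $X$ is the image of the fundamental group of its face. We call $K=\Lambda(H)$ the \textit{piece} of $X$. It contains each limit point whose ray eventually stays in $X$, and it is the closure of the set of points of class $X$. Pieces are always indexed by their regions.

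\subsection{Known results}

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $\Lambda(G)$ has area zero \cite{Can93,Ago04,CG06}. If it is connected, it is locally connected \cite{Mj17}.
\item\label{K2} If $H<G$ is finitely generated, then $\HH^3/H\to M$ maps a neighborhood of each degenerate end finite-to-one onto a neighborhood of a degenerate end \cite{Can96}.
\item\label{K3} If $H_1,H_2<G$ are finitely generated, then each point of $\Lambda(H_1)\cap\Lambda(H_2)$ lies in $\Lambda(H_1\cap H_2)$ or is fixed by parabolic elements of $H_1$ and $H_2$ that generate a group of rank two \cite{And96}.
\item\label{K4} Each point of $\Lambda(G)$ is the limit of $\beta_jo$ for some edge path $(\beta_j)$ in the Cayley graph of $G$. This follows from the existence of Cannon--Thurston maps \cite{Mj17}.
\item\label{K5} Suppose that $G\cong\pi_1(S)$, where $S$ is a hyperbolic surface of finite area whose cusps are parabolic in $G$. Let $\lambda^+,\lambda^-\subset\HH^2$ be the lifts of the ending laminations and non-peripheral parabolic curves on the two sides of $M\cong S\times\mathbb R$. The orbit map extends continuously to a surjection $i\colon\partial\HH^2\to\Lambda(G)$. Its fibers are generated by identifying the ideal points of each leaf, complementary polygon and crown of $\lambda^+$ and of $\lambda^-$ \cite{Mj14,Mj17}.
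\end{enumerate}

\subsection{Two compactness lemmas}

\begin{lemma}\label{lem:null}
If $H<G$ is finitely generated and non-elementary, then the sets $\gamma\Lambda(H)$, $\gamma\in G/H$, form a null family. In particular, the pieces form a null family.
\end{lemma}

\begin{proof}
If $\diam\gamma\Lambda(H)\geq\varepsilon$, then $\gamma^{-1}o$ is within bounded distance of $C(H)$. Distinct cosets give distinct points of $\HH^3/H$ over the same point of $M$. These points avoid the deep parts of the cusps, so they lie in a compact set or in degenerate ends. By \ref{K2} there are finitely many.
\end{proof}

\begin{lemma}\label{lem:blow}
Let $A_n$ be M\"obius maps with $A_n(\Lambda(G))\to Z$ in the Hausdorff metric, and let $p_n=A_n^{-1}(o)$. If $(p_n)$ is bounded in $M$, then $Z$ is a M\"obius image of $\Lambda(G)$. If $(p_n)$ leaves every compact subset of $M$, then $Z$ is a point, is a circle, or has interior points. The last alternative holds if the points $p_n$ lie in $C(G)$ and in degenerate regions.
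\end{lemma}

\begin{proof}
The first assertion is clear. For the others we pass to subsequences. If $d(p_n,C(G))\to\infty$, then $Z$ is a point. Otherwise we may assume that all $p_n$ lie in $C(G)$ and in one region. If $d(p_n,\partial C(G))\to\infty$, then $Z=\Ch$. In the remaining case the points $p_n$ go up a rank one cusp, since $\partial C(G)/G$ has finite area. Normalize its generator to be $z+1$, so that the heights of $p_n$ tend to infinity. If the region is a horoball, then $\Lambda(G)$ lies in a horizontal strip and $Z$ is a circle. If it is degenerate, then $\Lambda(G)$ is $1$-dense in a half-plane, because the distance to $\partial C(G)$ tends to infinity in a degenerate end. Then $Z$ contains a disk.
\end{proof}

\section{Symmetries and linearization}\label{sec:sym}

\subsection{Standing assumptions}

From now on $\Gamma$ and $\Lambda$ are as in Theorem \ref{thm:main}, $\Omega=\Ch\setminus\Lambda$, and $f$ is the rational map, with Julia set $\J$. Passing to a subgroup of finite index, we assume that $\Gamma$ is torsion-free. The notation $N,P,\Delta$ refers to $\Gamma$. The theorem is clear if $\Lambda$ is a Jordan curve, so we exclude this case. Since $\Gamma$ acts minimally on the continuum $\Lambda$, no open subset of $\Lambda$ then embeds in a circle.

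A \textit{local symmetry} is a quasiconformal embedding $h\colon U\to\Ch$ with $h(U\cap\Lambda)=h(U)\cap\Lambda$. It is a \textit{symmetry} if $U=\Ch$.

\subsection{Symmetries}

\begin{lemma}\label{lem:sym}
An $L$-quasiconformal symmetry extends to a quasi-isometry of $\HH^3$ that preserves $\Gamma o$ up to bounded distance, with constants depending only on $L$ and $\Gamma$. It permutes the classes, and hence the pieces and the bounded parabolic points.
\end{lemma}

\begin{proof}
Let $q$ also denote the Douady--Earle extension. For $\gamma\in\Gamma$ take a M\"obius map $A$ with $A^{-1}(o)=q(\gamma o)$. The maps $Aq\gamma$ lie in a compact family, so every limit of the sets $A(\Lambda)=Aq\gamma(\Lambda)$ is a quasiconformal image of $\Lambda$. By Lemma \ref{lem:blow}, $q(\gamma o)$ is uniformly close to $\Gamma o$. The same applies to $q^{-1}$. Two non-conical points have the same class exactly when, for each $r$, the tails of their rays can be joined in $C(\Gamma)$ outside the $r$-neighborhood of $\Gamma o$. This condition is preserved by $q$. Finally, a class is degenerate exactly when it contains more than one point.
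\end{proof}

Let $H<\Gamma$ be finitely generated and non-elementary. We call $K=\Lambda(H)$ \textit{rigid} if every sequence of uniformly quasiconformal symmetries that converges to the identity is eventually the identity on $K$.

\begin{lemma}[Local rigidity]\label{lem:local}
Let $K=\Lambda(H)$ be rigid and let $h$ be an $L$-quasiconformal local symmetry defined on $U$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item For each $z\in K\cap U$ there is a symmetry $q$ with $h(z)=q(z)$.
\item Suppose that $K\subset U$ and that $\Ch\setminus K$ is a simply connected domain on which $H$ acts cocompactly. Then there is an $L$-quasiconformal symmetry $q$ such that $q^{-1}h$ is the identity on $K$ and moves all points of $\Ch\setminus K$ close enough to $K$ by hyperbolic distance at most $C(L,H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $\beta_j\in\Gamma$ with $\beta_jo\to z\in U$ and $\beta_j^{-1}o\to w$. The domains of $h\beta_j$ exhaust $\Ch\setminus\{w\}$. For suitable M\"obius maps $A_j$, a subsequence of $A_jh\beta_j$ converges to an $L$-quasiconformal homeomorphism of $\Ch$, which maps $\Lambda$ onto $\lim A_j(\Lambda)$. By Lemma \ref{lem:blow} we may take $A_j\in\Gamma$, and then the limit is a symmetry. Consequently we can choose $L$-quasiconformal symmetries $q_\beta$, $\beta\in\Gamma$, such that the maps
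\[
e_\beta=\beta^{-1}q_\beta^{-1}h\beta
\]
converge to the identity locally uniformly on $\Ch\setminus\{w\}$ along every such sequence.

For a generator $s$ of $H$ we have $\beta^{-1}q_{\beta s}^{-1}q_\beta\beta=se_{\beta s}s^{-1}e_\beta^{-1}$. The left side is an $L^2$-quasiconformal symmetry and the right side tends to the identity. By rigidity, $q_{\beta s}=q_\beta$ on $K$ whenever $\beta\in H$ and $\beta o$ is close enough to a given compact subset of $K\cap U$.

For (1), take an edge path $(\beta_j)$ in $H$ with $\beta_jo\to z$, as in \ref{K4}. For large $j$ the maps $q_{\beta_j}$ agree on $K$ with one symmetry $q$, so they are equicontinuous. Pass to a subsequence with $\beta_j^{-1}o\to w$ and take $x\neq w$. Both $\beta_j(x)$ and $\beta_je_{\beta_j}(x)$ tend to $z$, and $h(\beta_j(x))=q_{\beta_j}(\beta_je_{\beta_j}(x))$. Hence $h(z)=q(z)$.

In (2) the group $H$ is one-ended, so there is one $q$ with $q_\beta=q$ on $K$ for all but finitely many $\beta\in H$. As above, $h=q$ on $K$. Write a point near $K$ as $\beta(x)$, with $x$ in a fixed compact subset of $\Ch\setminus K$. Then
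\[
\beta^{-1}q^{-1}h\beta(x)=(\beta^{-1}q^{-1}q_\beta\beta)(e_\beta(x)).
\]
The maps in parentheses are $L^2$-quasiconformal and fix $K$ pointwise, so they lie in a compact family. This gives the bound.
\end{proof}

\subsection{Linearization}

\begin{proposition}\label{prop:lin}
After replacing $f$ by an iterate, there are a conical point $b\in\Lambda$, a quasiregular map $\pi\colon\Ch\setminus\{b\}\to\Ch$ with $\pi^{-1}(\J)=\Lambda\setminus\{b\}$, and a symmetry $g$ with $\pi g=f\pi$. The map $g$ is conjugate to a loxodromic map and has attracting fixed point $b$.
\end{proposition}

\begin{proof}
Let $\phi$ be a local equivalence from $\J$ to $\Lambda$. We may assume that its domain contains a repelling fixed point of $f$, with multiplier $\mu$. Let $\psi\colon\C\to\Ch$ be the linearizing map, so that $\psi(\mu z)=f(\psi(z))$, and let $\J'=\psi^{-1}(\J)\cup\{\infty\}$. After normalization by M\"obius maps $A_n$, a subsequence of the maps $A_n\phi\psi(\mu^{-n}z)$ converges to a quasiconformal homeomorphism $\Phi$ with $\Phi(\J')=\lim A_n(\Lambda)$. This set is nowhere dense and is not a point or a circle. By Lemma \ref{lem:blow} we may assume that it is $\Lambda$. Put $b=\Phi(\infty)$, $\pi=\psi\Phi^{-1}$ and $g(z)=\Phi(\mu\Phi^{-1}(z))$. Since $\mu\J'=\J'$, all limits of magnifications of $\Lambda$ at $b$ are quasiconformal images of $\Lambda$. By Lemma \ref{lem:blow}, $b$ is conical.
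\end{proof}

We write $\chi_n=f^n\pi$. We fix compact sets $B\subset\operatorname{int}B'$ in $\Ch\setminus\{b\}$ with $\pi(B)\supset\J$. Each path starting in $\J$ has a lift under $\pi$ that starts in $B$ and either covers the whole path or leaves $B'$. If the path has diameter at least $\varepsilon$, the lift has diameter at least $c(\varepsilon)>0$.

\begin{lemma}\label{lem:shrink}
There is $\delta>0$ such that each continuum $E\subset\J$ that separates the sphere satisfies $\diam f^n(E)>\delta$ for some $n\geq0$.
\end{lemma}

\begin{proof}
For a small continuum $E$, let $\widehat E$ be the complement of the largest component of $\Ch\setminus E$. If $\delta$ is small and $\diam E\leq\delta$, then $f(\widehat E)\subset\widehat{f(E)}$, since $f$ is open and uniformly continuous. If the lemma fails for $E$, then all forward images of a component of $\widehat E\setminus E$ have diameter at most $\delta$. By Montel's theorem this is a Fatou component. By Sullivan's theorem it is eventually mapped onto one of the finitely many periodic components, which is impossible for small $\delta$.
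\end{proof}

\section{Rigid subsets of the limit set}\label{sec:rigid}

A \textit{Schottky set} is the complement of a union of at least three disjoint round open disks. Quasisymmetric maps between Schottky sets of area zero are M\"obius \cite{BKM09}. Hence, if a limit set $K$ is a quasiconformal image of a Schottky set, the quasiconformal homeomorphisms preserving $K$ act on it as a conjugate of a group of M\"obius maps. This group is discrete, since the identity component of its closure preserves every disk.

We call a set $Y$ \textit{robust} if, for every countable set $Z$, the set $Y\setminus Z$ is arcwise connected, is dense in $Y$ and contains a Jordan curve.

\begin{proposition}\label{prop:rigid}
There is no finitely generated subgroup of $\Gamma$ whose limit set $K$ has all of the following properties.
\begin{enumerate}[label=\normalfont(R\arabic*)]
\item\label{R1} The images of $K$ under symmetries form a null family.
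\item\label{R2} $K$ is a quasiconformal image of a Schottky set.
\item\label{R3} $K$ is the closure of a robust set $Y$, and each symmetry that fixes uncountably many points of $Y$ is the identity on $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the set of restrictions of symmetries to $K$, and let $\mathcal G\subset\mathcal Q$ be the discrete group of those that preserve $K$. By \ref{R1}, $\mathcal Q$ is countable and $K$ is rigid. Let $Z$ be the set of $z\in Y$ such that two elements of $\mathcal Q$ agree at $z$, or $q(z)=b$ for some $q\in\mathcal Q$, or some $\chi_n(q(z))$ is a critical value of some $\chi_m$. By \ref{R3}, $Z$ is countable. We claim that for $q\in\mathcal Q$,
\begin{equation}\label{eq:cont}
\text{if $\chi_mq=\chi_n$ at one point of $Y\setminus Z$, then $\chi_mq=\chi_n$ on $Y\setminus Z$.}
\end{equation}
It suffices to show that on an arc $A\subset Y\setminus Z$ the set where equality holds is open. At a point $z$ of this set, let $h$ be the branch of $\chi_m^{-1}\chi_n$ with $h(z)=q(z)$. It is a local symmetry. By Lemma \ref{lem:local}, a subarc of $A$ around $z$ is covered by the closed sets $\{h=q'\}$, $q'\in\mathcal Q$, and these are disjoint on $A$. By Sierpi\'nski's theorem an arc has no non-trivial partition into countably many closed sets. Thus $h=q$ on the subarc, which proves \eqref{eq:cont}.

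Suppose first that $K\neq\Lambda$. After translating $K$ by $\Gamma$ we have $b\notin K$. Take a Jordan curve $C\subset Y\setminus Z$. Each $\chi_n$ is locally injective along $C$, so $\chi_n(C)$ separates the sphere. By Lemma \ref{lem:shrink},
\begin{equation}\label{eq:big}
\diam\chi_n(C)>\delta\quad\text{for infinitely many $n$.}
\end{equation}
Fix $z\in C$. For such $n$, apply Lemma \ref{lem:local} to a branch of $\pi^{-1}\chi_n$ that sends $z$ into $B$. With \eqref{eq:cont}, this gives $q_n\in\mathcal Q$ such that $q_n(z)\in B$ and $\pi q_n=\chi_n$ on $Y\setminus Z$. The diameters of $q_n(C)$ are bounded below, so $q_n(K)=q_m(K)$ for some $n<m$. By continuity, $r=q_n^{-1}q_m\in\mathcal G$ satisfies $\chi_nr=f^{m-n}\chi_n$ on $K$. If $r$ has finite order, an iterate of $f$ has infinitely many fixed points, which is absurd. Otherwise $r^j(C)$ shrinks to a point, since $C$ avoids the fixed points of $r$. Then $\diam\chi_l(C)\to0$, contrary to \eqref{eq:big}.

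Suppose now that $K=\Lambda$. Since $\pi g=f\pi$, every punctured neighborhood of $b$ in $\Lambda$ is mapped by $\pi$ onto $\J$. So for $z\in Y\setminus Z$ there are infinitely many $w$ with $\pi(w)=\pi(z)$. Each of them gives $q\in\mathcal G$ with $q(z)=w$ and $\pi q=\pi$. Such a $q$ fixes $b$, because $\pi|_\Lambda$ has no limit at $b$. In the discrete group $\mathcal G$, the stabilizer of $b$ contains $\langle g\rangle$ with finite index. Hence $\pi=\pi g^k=f^k\pi$ on $\Lambda\setminus\{b\}$ for some $k\geq1$, which is again absurd.
\end{proof}

\subsection{Verifying the hypotheses}

\begin{lemma}\label{lem:schottky}
Let $G$ be as in Section \ref{sec:prelim}. Suppose that the components of $\Omega(G)$ are quasidisks and that the closures of any two share at most one point. Then $\Lambda(G)$ is a quasiconformal image of a Schottky set.
\end{lemma}

\begin{proof}
By a theorem of Ntalampekos \cite[Theorem 1.1]{Nta25}, it suffices to map each pair of components $U,V$ to round disks by a uniformly quasiconformal homeomorphism of $\Ch$. The components form finitely many orbits, so they are uniform quasidisks. Pairs whose distance is at least the smaller diameter are therefore covered by \cite{Bon11}.

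We claim that the other pairs form finitely many orbits. For them, the convex hulls of $\partial U$ and $\partial V$ are a bounded distance apart. Fix $U$. Modulo its stabilizer, the hull of $\partial V$ passes near a fixed compact set or near a point high in one of the finitely many cusps of $U$. The first case leaves finitely many $V$, by Lemma \ref{lem:null}. In the second, normalize the cusp to be $z+1$. Then $V$ has large Euclidean diameter, so it contains a disk of radius $1$ and is invariant under $z+1$. At most two quasidisk components are invariant. This proves the claim.

It remains to treat a single pair. If the closures are disjoint, this is clear. Otherwise, by \ref{K3}, both components are invariant under a parabolic element, say $z+1$. Their images under $e^{2\pi iz}$ are punctured quasidisks around $0$ and $\infty$ with disjoint closures. Straighten these to round disks centered at $0$ and $\infty$, and lift.
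\end{proof}

\begin{lemma}\label{lem:robust}
Let $V\subset N$ be a compact $\pi_1$-injective submanifold and $G=\pi_1(V)$. Suppose that $\partial V=\Sigma\cup\Sigma'$, where $\partial\Sigma\subset P$ and $\Sigma'$ consists of tori, degenerate components of $\partial N\setminus P$, and annuli in $P$. Suppose that each component of $\Sigma$ is incompressible, has negative Euler characteristic and carries a subgroup of infinite index in $G$. Assume also the following.
\begin{enumerate}[label=\normalfont(\alph*)]
\item The stabilizers $Q<G$ of distinct lifts of components of $\Sigma$ intersect trivially.
\item No non-peripheral curve of $\Sigma$ is homotopic in $V$ into one of the tori or annuli of $\Sigma'$.
\end{enumerate}
Then $\Lambda(G)$ satisfies \ref{R2} and is the closure of the robust set $Y=\Lambda(G)\setminus\bigcup_Q\Lambda(Q)$.
\end{lemma}

\begin{proof}
The lift of $V$ is a compact core of $\HH^3/G$. Extend $\Sigma$ along $\partial\Sigma$ into the cusps. By tameness each component cuts off a product region, and these regions carry the whole conformal boundary of $G$. They lift to disjoint half-spaces $O_Q\subset\HH^3$. In $\HH^3/Q$, the side opposite to $O_Q$ has no accidental cusps by (a) and (b). It is not degenerate by \ref{K2}, since $Q$ has infinite index. So it corresponds to an invariant simply connected component of $\Omega(Q)$. The complement $B_Q$ of this component is the ideal boundary of $O_Q$. It is a non-separating continuum with boundary $\Lambda(Q)$.

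Two sets $B_Q$ can meet only along their boundaries, so they are disjoint by (a), (b) and \ref{K3}. They form a null family by Lemma \ref{lem:null}, and $Y=\Ch\setminus\bigcup B_Q$. By Moore's theorem, collapsing each $B_Q$ to a point gives a sphere. Thus $Y$ is homeomorphic to a sphere minus a countable set, and it is robust. It is dense in $\Lambda(G)$ because it is $G$-invariant.

Each component of $\Omega(G)$ is a component of some $\Omega(Q)$ other than the invariant one above, so it is a quasidisk. The stabilizers of two of them share at most a cusp subgroup. By \ref{K3}, Lemma \ref{lem:schottky} applies.
\end{proof}

\subsection{Compressible faces}

\begin{proposition}\label{prop:incomp}
Every degenerate face of $N$ is incompressible.
\end{proposition}

\begin{proof}
Suppose that the face $F$ is compressible. Let $X$ be a region behind $F$, with stabilizer $H$. Then $H=\pi_1(W)$, where $W$ is the relative compression body neighborhood of $F$ \cite[Chapter 3]{CM04}. The frontier of $W$ is incompressible, and $H$ is the free product of the groups of its components and a free group. The conformal boundary of $H$ lies behind the frontier, so $\Lambda(H)$ is connected, and it is locally connected by \ref{K1}.

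Cut $W$ along a maximal family of disjoint non-parallel annuli that join cores of annuli of $P\cap F$ to non-peripheral curves of the frontier. A compressing disk can be made disjoint from them. So one of the resulting parts $V$ is a compression body that is not a product. Lemma \ref{lem:robust} applies to $V$, with $\Sigma$ its non-toral frontier: (a) holds for free factors, and (b) holds by maximality and the annulus theorem. Thus $K=\Lambda(\pi_1V)$ satisfies \ref{R2} and is the closure of a robust set $Y$. We verify \ref{R1} and \ref{R3}, contradicting Proposition \ref{prop:rigid}.

Cut $W$ only along those annuli that extend to the conformal boundary of $H$. Let $G^+$ be the group of the part containing $V$, and let $K^+=\Lambda(G^+)\supset K$. This is the decomposition of $H$ along its accidental parabolics \cite{AM77}. Thus the components of $\Omega(G^+)$ are quasidisks, and each point of $\Lambda(H)\setminus K^+$ is cut off from $K^+$ by one point. As before, Lemma \ref{lem:schottky} applies to $G^+$. In particular $K^+$ is a cyclic element of $\Lambda(H)$, that is, a maximal subcontinuum without cut points.

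The non-degenerate cyclic elements of a locally connected continuum form a null family, and any two share at most one point \cite[Chapter IV]{Why42}. Since symmetries permute the pieces, the images of $K^+$ form a null family. The symmetries preserving $K^+$ act on it as a discrete group with the same limit set as $G^+$. By Ahlfors' finiteness theorem, $G^+$ has finite index in this group. Now \ref{R1} follows from Lemma \ref{lem:null}.

A degenerate region other than $X$ lies in one of the half-spaces $O_Q$, so its piece is disjoint from $Y$. Hence a symmetry that fixes three points of $Y$ preserves $\Lambda(H)$, and then preserves $K^+$. It acts there as a M\"obius map, so it is the identity on $K^+$. This proves \ref{R3}.
\end{proof}

\section{Hairy arcs}\label{sec:hairy}

In this section we show that the pieces wander under the dynamics of $f$.

\begin{definition}
Let $A\subset S\subset\Ch$ be compact. We say that $A$ is \textit{hairy} in $S$ if every Hausdorff limit of magnifications of $S$, at points $z_n\in A$ and scales $t_n\to0$, has interior points. A \textit{tree} of $S$ is a maximal set with more than one point in which any two points are joined by a hairy arc.
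\end{definition}

Compact subsets and finite unions of hairy sets are hairy, and a hairy set stays hairy when $S$ is enlarged. If $\chi$ is a non-constant quasiregular map near $A$ and $\chi^{-1}(S')=S$ there, then $A$ is hairy in $S$ if and only if $\chi(A)$ is hairy in $S'$. Indeed, the normalized magnifications of $\chi$ subconverge to proper quasiregular maps of $\C$. In particular, $f$ maps each tree of $\J$ into a tree.

\begin{proposition}\label{prop:wander}
Let $T$ be a tree of $\J$, and let $T_n$ be the tree containing $f^n(T)$. Then the trees $T_n$ are distinct and $\diam T_n\to0$.
\end{proposition}

\subsection{Trees in the limit set}

By Lemma \ref{lem:blow}, a non-degenerate continuum $A\subset\Lambda(G)$ is hairy if and only if the rays $[o,z)$, $z\in A$, leave each compact subset of $\HH^3/G$ uniformly. In that case their tails lie in one region, by connectedness. This region is degenerate, since a horoball is the class of only one point. We call it the class of $A$.

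\begin{lemma}\label{lem:tree}
Let $X$ be a degenerate region of $\Gamma$, with stabilizer $H$ and piece $K$. There are a dendrite $D$ and a continuous surjection $j\colon D\to K$ with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item Each arc consisting of cut points of $D$ is mapped onto a hairy arc of class $X$.
\item Conical points and points of class $X$ have only one preimage.
\item If $K$ contains no Jordan curve, then $j$ is a homeomorphism and each point of $K$ is conical or of class $X$. If moreover the face of $X$ is closed, then $H$ acts cocompactly on $\Ch\setminus K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:incomp}, $H$ is a surface group and $X$ is also a region for $H$, lying on one side, say the upper one. Since $K\neq\Ch$, the lower side has a geometrically finite end. We use the notation of \ref{K5}. All complementary regions of $\lambda^+$ are polygons or crowns. Collapsing these and the leaves of $\lambda^+$ turns the closed disk into a dendrite $D$, whose cut points are the images of the leaves. The map $i$ descends to $j\colon D\to K$.

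Let $I$ be an arc of cut points. Its points are represented by leaves that meet a fixed compact subset of $\HH^2$. Suppose that the rays to $j(I)$ do not leave the compact subsets of $\HH^3/H$ uniformly. Then there are such leaves $\ell_n$, with images $z_n$, and $\beta_n\to\infty$ in $H$, such that $\beta_no$ is within bounded distance of $[o,z_n)$. Along a subsequence, $\beta_n^{-1}z_n\to z$ and $\beta_n^{-1}o\to w$, where $z\neq w$. On the other hand, we may assume that the corresponding orbit points in $\HH^2$ tend to some $\omega\in\partial\HH^2$, and then $i(\omega)=w$. The leaves $\beta_n^{-1}\ell_n$ pass near these orbit points, so one of their endpoints tends to $\omega$. Hence $z=i(\omega)=w$, a contradiction.

Thus the sets $j(I)$ are hairy in $K$, and so in $\Lambda$. Their union is connected and $H$-invariant, so they have a common $H$-invariant class for $H$. Regions on the lower side have stabilizers of infinite index, so this class is $X$.

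By \ref{K5}, a point $z$ with two preimages is the image of a leaf of $\lambda^-$. If the leaf covers a closed curve, then $z$ is a parabolic point whose cusp is on the lower side. Otherwise the leaf lies in a lower degenerate face of $H$. The preceding argument, applied to that face, shows that $z$ is hairy and that its ray ends in a lower region. In both cases $z$ is not conical and not of class $X$. This proves (2) and completes (1).

If $\lambda^-\neq\emptyset$, it contains a leaf covering a closed curve. Its image is not of class $X$, so its endpoints give distinct points of $D$. The arc between them is mapped onto a Jordan curve. If $\lambda^-=\emptyset$, the lower side is a single geometrically finite end, and (3) follows.
\end{proof}

By (2), a hairy arc of class $X$ lifts to an arc of $D$, whose interior consists of cut points. Hence the hairy arcs of class $X$ form exactly one tree, which is dense in $K$ and contains no hairy Jordan curve. Every tree of $\Lambda$ arises in this way.

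\subsection{Trees in the Julia set}

\begin{lemma}\label{lem:arcs}
The set $\J$ contains no hairy Jordan curve, and every family of disjoint hairy arcs in $\J$ is null.
\end{lemma}

\begin{proof}
The $\pi$-preimage of a hairy Jordan curve is a locally finite graph in $\Ch\setminus\{b\}$ without endpoints and without Jordan curves. So it contains a line with both ends tending to $b$. This line lies in one tree and lifts to an open arc in its dendrite. The two ends of that arc are distinct preimages of the conical point $b$, contrary to Lemma \ref{lem:tree}(2).

Disjoint hairy arcs of diameter at least $\varepsilon$ have disjoint partial lifts of diameter at least $c(\varepsilon)$. These lie in finitely many pieces and lift to the corresponding dendrites. In a dendrite, disjoint arcs form a null family.
\end{proof}

We will use the theorem of P\'erez-Marco \cite{PM95} that no orbit of a holomorphic germ converges to an irrationally indifferent fixed point, except that of the point itself. Together with the flower theorem, it shows that an orbit in $\J$ cannot converge to a periodic point without landing on it.

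\begin{proof}[Proof of Proposition \ref{prop:wander}]
By Lemma \ref{lem:arcs} the trees of $\J$ form a null family. So it suffices to exclude $F(T)\subset T$, where $T$ is a tree and $F$ is an iterate of $f$. Two points $z,w\in T$ are joined by a unique hairy arc $[z,w]$.

\textit{Case 1: $F$ fixes a point $y\in T$.} The limits of magnifications of $\J$ at a repelling or parabolic point are nowhere dense. So $y$ is irrationally indifferent. The map $F$ acts injectively on the germs of hairy arcs issuing from $y$. If some germ is periodic, then an iterate of $F$ or its local inverse has an orbit that converges to $y$ along an arc, which is impossible. Otherwise the images of a germ determine disjoint branches $B_0,B_1,\dots$ of $T$ at $y$. These shrink to $y$ by Lemma \ref{lem:arcs}. For large $n$ the branch $B_n$ contains no preimage of $y$, so $F(B_n)\subset B_{n+1}$. Again an orbit converges to $y$.

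\textit{Case 2: $F$ has no fixed point in $T$.} Fix $p\in T$ and write $z\leq w$ if $z\in[p,w]$. Call $z$ \textit{pushed} if $z\leq F(z)$. The point $p$ is pushed. Every sufficiently short arc around a given point of $T$ is disjoint from its image, and that image is connected by hairy arcs. This has two consequences. If $z$ is pushed, so are the points of $[z,F(z)]$ near $z$. An increasing limit of pushed points on an arc is pushed.

Choose pushed points $p=z_0<z_1<\cdots$ so that $\diam[z_n,z_{n+1}]$ is at least half the supremum of its possible values. By Lemma \ref{lem:arcs}, the ray $R=\bigcup[p,z_n]$ converges to a point $y\in\J$. No $w\in T$ satisfies $w\geq z_n$ for all $n$. Otherwise $y\in[p,w]$ would be pushed, and a pushed point beyond $y$ would contradict the choice of $z_{n+1}$ for large $n$.

The sets $E_n=\{w\in T:w\geq z_n\}$ therefore have empty intersection. They shrink to $y$, for otherwise infinitely many disjoint arcs of definite size would branch off $R$. Since $F(z_n)\in E_n$, we get $F(y)=y$, and $F$ is injective near $y$. Fix a large $m$ and choose $l$ with $F(z_m)\notin E_l$. For all large $n$ we have $F([z_m,z_n])=[F(z_m),F(z_n)]\supset[z_l,z_n]$. So $F$ maps a tail of $R$ homeomorphically onto a tail of $R$, without fixed points, and moves $z_n$ forward. The orbit of $z_n$ converges to $y$ along $R$, which is impossible.
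\end{proof}

\section{Isolation of the pieces}\label{sec:isolated}

Let $K$ be a piece with tree $T$. Note that $b\notin T$. Let $K_n$ be the closure of the tree of $\J$ that contains $\chi_n(T)$. Then $\chi_n(K\setminus\{b\})\subset K_n$ and $f(K_n)\subset K_{n+1}$. By Proposition \ref{prop:wander}, $\diam K_n\to0$.

\begin{proposition}\label{prop:isolated}
The pieces are pairwise disjoint dendrites, and none of them meets the closure of a component of $\Omega$. For large $n$, the set $K_n$ avoids any given finite set and $f$ is injective near $K_n$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:shrink}, $K_n$ does not separate the sphere for large $n$. We also use the following observation. Cover $\J$ by finitely many small disks, each of which is properly covered under $\pi$ by a disk in $B'$. For large $n$, $K_n$ lies in one of them. By path lifting, the preimage of its tree in the covering disk is a finite union of trees. So the preimage of $K_n$ there is a finite union of pieces, and different $n$ give different pieces.

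\textit{Step 1: each piece is a dendrite.} Suppose that $K=\Lambda(H)$ contains a Jordan curve. It is a proper subset of $K$, since $H$ is geometrically infinite. For each $n$, some element of $H$ moves the curve into a disk on which $\chi_n$ is injective. Then every $K_n$ separates the sphere, a contradiction. So Lemma \ref{lem:tree}(3) applies.

\textit{Step 2: injectivity.} A point $z$ has at most one class. So if it lies in two pieces, it is conical. Then there are $\gamma_l\in\Gamma$ and points $u\neq v$ such that $\gamma_l(z)\to u$ and $\gamma_l\to v$ away from $z$. The images of each piece through $z$ have diameter eventually at least half the distance from $u$ to $v$. Hence only finitely many pieces contain $z$. By the observation, a given point lies in only finitely many $K_n$. Thus there is $n_0$ such that for $n\geq n_0$ the set $K_{n+1}$ is a non-separating continuum without critical values. Then $f$ is injective near $K_n$.

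\textit{Step 3: disjointness.} Suppose that two pieces meet at $z$. Their images under $\gamma_l$ are constant along a subsequence. So there are two pieces $K,K'$ that contain both $u$ and $v$. These points are conical. The arcs from $u$ to $v$ in $K$ and $K'$ have their interiors in the respective trees, so they form a Jordan curve. Moving $K'$ by an element of the stabilizer of $K$, we may assume that $\chi_{n_0}$ is injective near this curve. For $n\geq n_0$, the map $\chi_n$ is then injective near $u$, and the points $\chi_n(u),\chi_n(v)$ are distinct and not hairy.

If the trees of $K_n$ and $K'_n$ are different, they contain disjoint open arcs from $\chi_n(u)$ to $\chi_n(v)$. If they are equal, this tree contains two disjoint rays landing at $\chi_n(u)$. In both cases $K_n\cup K'_n$ contains a Jordan curve. For large $n$ this contradicts Lemma \ref{lem:shrink}. So the pieces are disjoint. By the observation, the sets $K_n$ with large $n$ are disjoint too.

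\textit{Step 4: components of $\Omega$.} The set $\J$ is locally connected by \ref{K1}. It is connected, being a forward image of a connected open subset. Suppose that $K$ meets the boundary of a component of $\Omega$. Applying $H$ and $\chi_{n_0}$, we find infinitely many points of $K_{n_0}$ on boundaries of Fatou components. By Step 2 and Sullivan's theorem, for each $m$ there is a large $n$ such that $K_n$ has $m$ points on the boundary of one periodic component. Choose a prime end at each of them.

On the circle of prime ends, the return map is conjugate to an irrational rotation or to $z^d$, where $d\geq2$ is bounded in terms of $f$. The iterates of our set consist of $m$ points in the same cyclic order, by Step 2. Their convex hulls are pairwise disjoint, since the continua $K_n$ are. For a rotation this is impossible if $m\geq2$. For $z^d$, Kiwi's theorem on wandering polygons states that $m\leq d$; see \cite{Kiw02,Chi07}. As $m$ is arbitrary, we have a contradiction.
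\end{proof}

In particular, every degenerate face is a closed surface. Indeed, a boundary annulus would give a parabolic point of a piece on the boundary of a component of $\Omega$. By Lemma \ref{lem:tree}(3), no piece contains a bounded parabolic point.

\section{Chains of components}\label{sec:clusters}

For a path $\alpha\colon[0,1]\to\Ch$ and $k\geq0$, the \textit{$k$-cost} of $\alpha$ is the number of points in the $k$-th Cantor--Bendixson derivative of $\alpha^{-1}(\Lambda)$. The $0$-cost counts the visits to $\Lambda$, and the $k$-cost is finite exactly when the $(k+1)$-cost is zero. Costs add when paths are concatenated at a point of $\Omega$. We define costs with respect to $\J$ in the same way. They are preserved by $\pi$, by $f$ and by symmetries.

Two points are \textit{$k$-equivalent} if they are equal or joined by a path of $k$-cost zero. A \textit{$k$-block} is a $k$-equivalence class that meets $\Omega$, and its closure is a \textit{$k$-cluster}. Thus the $0$-blocks are the components of $\Omega$. A path of finite $k$-cost $n$ is divided by $n$ parameter values into at most $n+1$ intervals, each mapped into a $k$-block. We call these intervals \textit{visits}. The main result of the section is the following.

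\begin{proposition}\label{prop:clusters}
No cluster of any level meets a piece.
\end{proposition}

\begin{lemma}\label{lem:clusters}
Suppose that no cluster of level less than $k$ meets a piece. Then the $k$-clusters form a null family, and the stabilizer $S$ of each $k$-block is finitely generated. If $k\geq1$, the closure of the block is the union of $\Lambda(S)$ and of $(k-1)$-clusters.
\end{lemma}

\begin{proof}
There are finitely many orbits of $k$-blocks. For $k=0$ the lemma follows from Ahlfors' finiteness theorem and Lemma \ref{lem:null}. For $k\geq1$ we use induction. Form a graph whose vertices are the $(k-1)$-blocks in the given $k$-block and the bounded parabolic points in their closures. Join such a point to the blocks whose closures contain it. Join two blocks if their closures share some other point $z$. This graph is connected.

A point $z$ as above lies in no piece, so $[o,z)$ does not stay in any region. It therefore returns to a fixed compact subset of $\HH^3/\Gamma$. Hence some element of $\Gamma$ makes both clusters larger than a fixed size. Similarly, a cluster through a bounded parabolic point can be given a definite size by the stabilizer of that point. So the edges lie in finitely many $\Gamma$-orbits. An element of $\Gamma$ that maps one edge to another lies in $S$. Thus $S$ acts on the graph with finite quotient and finitely generated vertex stabilizers, and it is finitely generated.

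The $(k-1)$-clusters in question form a null family and each meets $\Lambda(S)$. This gives the description of the closure. With Lemma \ref{lem:null} it shows that the $k$-clusters form a null family.
\end{proof}

\begin{lemma}\label{lem:piecerigid}
Every piece $K=\Lambda(H)$ is rigid.
\end{lemma}

\begin{proof}
We use two facts about geometrically finite pared manifolds. A quasi-isometry of the fundamental group that coarsely permutes the peripheral cosets induces a quasisymmetric map of the limit set, quantitatively \cite{MS20}, \cite[Section 3]{HLe20}. If the boundary is incompressible, the tree dual to the characteristic annulus decomposition is determined by the topology of the limit set, so it is preserved by such maps \cite[Section 4]{HLe20}, \cite{HH19}.

Let $P_0=P\setminus\Delta$. The pared manifold $(N,P_0)$ has incompressible boundary. No essential annulus of it ends on the face of $K$, because its core would fix a point of $K$ that lies in another piece, lies in the closure of a component of $\Omega$, or is bounded parabolic. So the face lies in an acylindrical part $(N_1,P_1)$ of the characteristic decomposition. By Thurston's theorem, $(N_1,P_1)$ has a geometrically finite structure with totally geodesic boundary. Its limit set $\Lambda_1$ is a Schottky set of area zero.

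Let $q_n$ be uniformly quasiconformal symmetries tending to the identity. By Lemma \ref{lem:sym} they induce uniform quasi-isometries of $\Gamma$ relative to $P_0$, which we may take to be the identity on balls exhausting $\Gamma$. For large $n$ these fix the vertex of the characteristic tree corresponding to $\pi_1(N_1)\supset H$. So they restrict, up to bounded distance, to uniform quasi-isometries of $\pi_1(N_1)$ relative to $P_1$. The induced quasisymmetric maps of $\Lambda_1$ tend to the identity. They lie in a discrete group of M\"obius maps, so they are eventually trivial. Then the quasi-isometries move $H$ a bounded distance, and $q_n$ is the identity on $K$.
\end{proof}

For the next lemma, let $K=\Lambda(H)$ be a piece and let $\gamma\in H$ be non-trivial. The group $H$ acts cocompactly on the hyperbolic plane $\Ch\setminus K$. Let $t\colon\Ch\setminus K\to\mathbb R$ be the nearest point projection to the axis of $\gamma$, parametrized by arclength so that $t\gamma=t+\ell$ with $\ell>0$.

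\begin{lemma}[A cheapest periodic path]\label{lem:rate}
Suppose that no $k$-cluster meets a piece, and that some $x\in\Omega$ is joined to $\gamma x$ by a path of finite $k$-cost. Then there are $\tau,C>0$ with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item Every path between points $z,w\notin K$ has $k$-cost at least $\tau|t(z)-t(w)|-C$.
\item For some $x\in\Omega$ and $p\geq1$ there is a path from $x$ to $\gamma^px$ of $k$-cost exactly $\tau p\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $k$-clusters are compact subsets of $\Ch\setminus K$, and paths of finite cost avoid $K$. By Lemma \ref{lem:clusters} and cocompactness, the clusters of hyperbolic diameter at least $\varepsilon$ form finitely many $H$-orbits. In particular, all diameters are at most some $D$. Define the \textit{rate} of a path from $x\in\Omega$ to $\gamma^px$ as its cost divided by $|p|\ell$, and let $\tau<\infty$ be the infimum of all rates. Then $\tau\geq1/D$. Put $\varepsilon=1/(2\tau+2)$. Call a block \textit{wide} if $t$ varies by at least $\varepsilon$ on it. Wide blocks lie within bounded distance of the axis, so they form a finite number $m$ of $\langle\gamma\rangle$-orbits.

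For (1), follow a path of finite cost from its first visit to a wide block until its last visit to a $\langle\gamma\rangle$-translate of that block, and repeat this on the remainder. We obtain at most $m$ disjoint subpaths with endpoints in $\Omega$, each joining a block to its translate by some $\gamma^p$. Such a subpath changes $t$ by at most $|p|\ell+D$. It costs at least $\tau|p|\ell$, since travel within a block is free. On each of the at most $m+1$ remaining subpaths, only the first and last blocks can be wide. So $t$ changes there by at most $2D$ plus $\varepsilon$ times the cost. Since $\varepsilon\leq1/\tau$, summing gives (1).

For (2), view a path from $x$ to $\gamma^px$ as a closed curve modulo $\langle\gamma\rangle$. If it visits a wide block twice, it splits into two closed curves of smaller cost, one of which has $p\neq0$ and no larger rate. So in computing $\tau$ we may restrict to curves of rate less than $\tau+1$ with at most $m$ visits to wide blocks. For these,
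\[
|p|\ell\leq\varepsilon(\tau+1)|p|\ell+mD=|p|\ell/2+mD.
\]
Thus $p$ and the integer cost are bounded, and the infimum is attained.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clusters}]
Suppose that $k+1$ is the least level at which a cluster meets a piece $K=\Lambda(H)$. By Proposition \ref{prop:isolated}, $k\geq0$. By Lemma \ref{lem:clusters} and \ref{K3}, some non-trivial $\gamma\in H$ preserves a $(k+1)$-block. So there is a path of finite $k$-cost from some $x\in\Omega$ to $\gamma x$. It avoids $K$, and its $\gamma$-translates form a path converging to a point of $K$.

We first arrange that all maps $\chi_n$ are injective near $K$. We may assume that $b\notin K$. For large $n$, the small set $K_n$ does not separate the sphere and avoids the critical values of $\pi|_{B'}$. So $\pi^{-1}$ has a branch near $K_n$, which maps $K_n$ onto a piece meeting $B$. The map $\pi^{-1}\chi_n$ carries the tail of the above path to a path in a $(k+1)$-block that converges to this new piece. We replace $K$ by the new piece and choose $\gamma$ again. By Proposition \ref{prop:isolated} the injectivity now holds.

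For large $n$ we thus have local symmetries $h_n=\pi^{-1}\chi_n$, defined near $K$, such that $h_n(K)$ meets $B$ and $\diam h_n(K)\to0$. Since $f$ is holomorphic, they are $L$-quasiconformal with $L$ independent of $n$.

Apply Lemma \ref{lem:rate} and replace $\gamma$ by $\gamma^p$. We obtain a $\gamma$-invariant path $\alpha$ through points $x_m=\gamma^mx\in\Omega$, $m\in\mathbb Z$, whose cost between $x_l$ and $x_m$ is $\tau\ell|m-l|$. Normalize so that $t(x_m)=m\ell$. After translating $\alpha$ by an element of $H$ and conjugating $\gamma$, we may assume that $\alpha$ avoids $b$. Below, constants do not depend on $l,m,n$.

Fix a large $l$. Choose $n$ so large that $\chi_n(x_l)$ and $\chi_n(x_{-l})$ lie in periodic Fatou components. These have diameter bounded below. Let $E$ be the complement of a disk of small fixed radius centered at a point of $h_n(K)\cap B$. Then the $\pi$-image of $\Ch\setminus E$ contains no periodic component. For large $n$ the set $E$ has hyperbolic diameter at most $1$ in $\Ch\setminus h_n(K)$. Let $q$ be the symmetry given for $h_n$ by Lemmas \ref{lem:piecerigid} and \ref{lem:local}(2). Then $q^{-1}(E)$ has bounded diameter in $\Ch\setminus K$. Let $s$ be a value of $t$ on it.

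Take $m$ so large that the bound of Lemma \ref{lem:local}(2) applies at $x_{\pm m}$. Follow $\chi_n\alpha$ from $\chi_n(x_m)$ back to $\chi_n(x_l)$, and continue within the Fatou component to a point outside $\pi(\Ch\setminus E)$. This path has cost $\tau\ell(m-l)$. Its lift under $\pi$ starting at $h_n(x_m)$ must reach $E$. Stop the lift there and apply $q^{-1}$. We obtain a path of cost at most $\tau\ell(m-l)$ from a point within bounded distance of $x_m$ to $q^{-1}(E)$. By Lemma \ref{lem:rate}(1),
\[
\tau(m\ell-s)-C'\leq\tau\ell(m-l),\quad\text{so}\quad s\geq l\ell-C'/\tau.
\]
The same argument with $x_{-m}$ and $x_{-l}$ gives $s\leq-l\ell+C'/\tau$. For large $l$ this is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Cut $N$ along an essential disk if there is one, and otherwise along an essential annulus. Repeat this with the resulting manifolds. By Haken finiteness the process stops \cite[Chapters III--IV]{Jac80}. Each \textit{terminal} manifold is a ball, or has incompressible boundary and no essential annuli. We call the limit sets of the conjugates of their fundamental groups \textit{terminal limit sets}.

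\begin{lemma}\label{lem:cuts}
All cuts are disjoint from $\Delta$. At each stage, no essential loop in a boundary component outside $\Delta$ is homotopic in $N$ into $\Delta$.
\end{lemma}

\begin{proof}
We first show that if $\gamma\neq1$ preserves a $k$-block, then its fixed points are $(k+1)$-equivalent to that block. Join $x\in\Omega$ to $\gamma x$ in the block by a path of $k$-cost zero. If the path avoids the fixed points, concatenate its translates. This covers $k=0$. If it contains a fixed point and $\gamma$ is parabolic, there is nothing to prove. If $\gamma$ is loxodromic, that point lies in a $(k-1)$-cluster visited by the path. These clusters form a null family by Proposition \ref{prop:clusters} and Lemma \ref{lem:clusters}. So a power of $\gamma$ preserves the $(k-1)$-block, and we use induction.

Next we assign, equivariantly, a $(k+1)$-block or a rank two parabolic point to each lift of a boundary component outside $\Delta$ at stage $k$. At stage $0$, a torus gets its parabolic point. Any other lift consists of components of $\Omega$ joined at parabolic points, and these lie in one $1$-block. After a cut, a new lift consists of parts of old lifts and of copies of the cutting surface. A disk meets only one old lift. The two old lifts joined by an annulus are preserved by its core, so the sets assigned to them are equivalent at the next level. This defines the assignment at the next stage.

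Hence the fixed points of a loop in such a boundary component lie in a cluster or are rank two parabolic points. They lie in no piece, which proves the second assertion at that stage. The next cut therefore does not join $\Delta$ to another boundary component. It does not have its whole boundary in $\Delta$ either, since $\Delta$ is incompressible and the pieces are disjoint.
\end{proof}

\begin{lemma}\label{lem:terminal}
Each robust set $Y\subset\Lambda$ lies in a terminal limit set. Two different terminal limit sets have countable intersection.
\end{lemma}

\begin{proof}
Suppose that $Y\subset\Lambda(G)$, where $G$ is the group of a manifold at some stage, and let $S$ be the next cut. By Lemma \ref{lem:cuts} and \ref{K2}, $\partial S$ avoids the degenerate faces of $G$. So we can realize $S$ in $(\HH^3\cup\Omega(G))/G$, letting it run vertically into a cusp wherever $\partial S$ crosses a cusp annulus or lies on a torus. The closures of the lifts of $S$ separate the closed ball and form a null family. They meet $\Lambda(G)$ only in the countable set $Z$ of fixed points of non-trivial elements of $G$.

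The connected set $Y\setminus Z$ lies on one side of each lift. An infinite nested sequence of sides shrinks to a point, so $Y\setminus Z$ lies in the closure of one complementary component of the lifts. That closure meets $\Lambda(G)\setminus Z$ only in the limit set of its stabilizer. Hence $Y$ lies in the limit set of a group of the next stage, and the first assertion follows by induction. Two different terminal limit sets lie on opposite sides of a lift at some stage, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a terminal manifold $V$ is not a ball. Let $\Sigma'$ be the union of $\Delta\cap V$ and the tori in $\partial V$. Since $V$ has no essential annuli, Lemma \ref{lem:robust} applies. So $K=\Lambda(\pi_1V)$ satisfies \ref{R2} and is the closure of a robust set $Y$. The same holds for every non-empty terminal limit set.

Let $q$ be a symmetry. By Lemma \ref{lem:terminal}, $q(K)\subset K'$ and $q^{-1}(K')\subset K''$ for terminal limit sets $K',K''$. Then $K\subset K''$, so $K=K''$ and $q(K)=K'$. Lemma \ref{lem:null} gives \ref{R1}. If $q$ fixes uncountably many points of $Y$, then $q(K)=K$, and $q$ acts on $K$ as a M\"obius map with three fixed points. This gives \ref{R3} and contradicts Proposition \ref{prop:rigid}.

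Thus all terminal manifolds are balls. The cuts miss $\Delta$, so $\Delta=\emptyset$ and $\Gamma$ is geometrically finite. By Lemma \ref{lem:terminal}, $\Lambda$ contains no robust set. In a Sierpi\'nski carpet, the points outside the peripheral circles form a robust set, by Moore's theorem. So $\Lambda$ contains no carpet.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:julia}]
Suppose that $\J$ is locally equivalent to such a limit set $\Lambda$. Then $\Lambda\neq\Ch$, so the group is geometrically finite and $\dim_H\Lambda<2$ \cite{Sul84}. Quasiconformal maps preserve this inequality, and $\J$ is a forward image of each of its open subsets. So $\dim_H\J<2$. Cutting a component of the conformal boundary along its accidental parabolics gives a quasi-Fuchsian subgroup. Hence every open subset of $\Lambda$ contains a Jordan curve, and $\J$ is not a dendrite. Finally, a carpet in $\J$ contains a small carpet that lifts homeomorphically under $\pi$, contrary to Theorem \ref{thm:main}(2).
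\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
If a limit set $\Lambda$ is a quasiconformal image of a connected polynomial Julia set, it is the boundary of a simply connected component of its complement. The stabilizer of that component is a finitely generated $B$-group with limit set $\Lambda$. It is geometrically finite by Theorem \ref{thm:main}. By \cite[Theorem A]{LMM26}, the limit set of a geometrically finite $B$-group is quasiconformally equivalent to the circle, to $\J(z^2-3/4)$, or to no Julia set, and the first two cases occur.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
A geometrically finite group without parabolic elements is convex cocompact. The assertion is clear for quasicircles. Otherwise, the proof of Theorem \ref{thm:main} gives a torsion-free subgroup of finite index with a finite hierarchy of splittings over trivial and cyclic groups that ends in trivial groups. By \cite{CM22}, a one-ended torsion-free hyperbolic group with such a hierarchy has conformal dimension $1$.
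\end{proof}

\end{document}
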